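# The local semicircle law below the scale 1/M for arbitrary variance profiles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a Hermitian random matrix with independent entries and a stochastic variance matrix $S$ whose entries are at most $1/M$. Erdős, Knowles, Yau and Yin proved a local semicircle law for $H$ on spectral scales $\eta\gg 1/M$. Smaller scales have since been reached for band matrices with specific geometry. We prove a local law below $1/M$ in the original generality. Its range and its error are governed by one quantity, the largest entry of the Green function of the random walk $S$. As consequences, we remove the stability hypothesis of the original theorem at the spectral edges, give a delocalization criterion on arbitrary graphs, and prove delocalization for band matrices in every dimension with general entries.

## 1. Introduction

### 1.1 Setting

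Let $H=H^*$ be an $N\times N$ matrix whose entries $(h_{ij})_{i\le j}$ are independent and centred, and real or complex. Put $s_{ij}=\mathbb E|h_{ij}|^2$, $S=(s_{ij})$ and $M=1/\max s_{ij}$. We make only the assumptions of [1]: for fixed constants $c_0>0$ and $C_p$,

$$\sum_j s_{ij}=1,\qquad M\ge N^{c_0},\qquad \mathbb E|h_{ij}|^p\le C_p\,s_{ij}^{p/2}\quad(p\in\mathbb N).\tag{1.1}$$

The smallest eigenvalue of $S$ is denoted by $-1+\delta_-$.

Throughout, $z=E+i\eta$ with $|E|\le10$ and $0<\eta\le10$. We write $\kappa=||E|-2|$, $G=(H-z)^{-1}$ and $m_N=N^{-1}\operatorname{tr}G$. Let $m$ solve $m+m^{-1}+z=0$ with $\operatorname{Im}m>0$. We use the elementary facts

$$c\le|m|<1,\qquad 1-|m|^2=\frac{|m|^2\eta}{\operatorname{Im}m},\qquad \operatorname{Im}m\le|1-m^2|\asymp\sqrt{\kappa+\eta},\tag{1.2}$$

and $\operatorname{Im}m\asymp\eta/\sqrt{\kappa+\eta}$ for $|E|\ge2$.

An event holds *with high probability* (w.h.p.) if it has probability at least $1-N^{-D}$ for every fixed $D$ and large $N$. We write $X\prec Y$ if $|X|\le N^\varepsilon Y$ w.h.p. for every fixed $\varepsilon>0$. All statements are uniform in $z$, $S$ and matrix indices.

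### 1.2 Previous results

Let $\widetilde\Gamma$ be the $\ell^\infty$ operator norm of $(1-m^2S)^{-1}$ on vectors of mean zero. The main theorem of Erdős, Knowles, Yau and Yin [1, Theorem 2.3] gives

$$\max_{i,j}|G_{ij}-\delta_{ij}m|\prec\Pi:=\sqrt{\frac{\operatorname{Im}m}{M\eta}}+\frac1{M\eta},\qquad |m_N-m|\prec\frac1{M\eta}\tag{1.3}$$

on a domain in which $M\eta\ge M^\gamma\widetilde\Gamma^3$ and $M\eta\ge M^{2\gamma}\widetilde\Gamma^4\operatorname{Im}m$. If also $|E|\ge2$ and $M\eta\sqrt{\kappa+\eta}\ge M^\gamma$, it gives

$$|m_N-m|\prec\frac1{M(\kappa+\eta)}+\frac1{(M\eta)^2\sqrt{\kappa+\eta}}.\tag{1.4}$$

Exactly bipartite profiles near $E=0$ were treated in [2]. To my knowledge these remain the best local laws for general $S$. They require $\eta\gg1/M$.

For band matrices of width $W$ in dimension $d$, where $M\asymp W^d$, this barrier has been passed.

- **$d=1$.** Yau and Yin [3] proved the optimal local law and delocalization for Gaussian block band matrices with $W\ge N^{1/2+\varepsilon}$. Erdős and Riabov [4] allowed general entries and general decaying profiles. Fan, Yang and Yin [5] treated Gaussian power-law profiles.
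- **$d\ge2$.** Dubova, K. Yang, Yau and Yin [6] for $d=2$, and Dubova, F. Yang, Yau and Yin [7] for $d\ge3$, treated Gaussian block models with $W\ge N^\varepsilon$. More general Gaussian band profiles are considered in [8], and the edge in $d=1,2$ in [9]. Lai and Yang [10] reached $W\ge(\log N)^{1+\varepsilon}$ for a Gaussian block model in $d=2$.

These works use the lattice geometry, through pointwise estimates on $(1-|m|^2S)^{-1}$. Those in $d\ge2$ also assume Gaussian entries.

### 1.3 New results

Define

$$B=B(z)=\max_{i,j}\Big(\frac{S}{1-|m|^2S}\Big)_{ij},\qquad \beta=\beta(z)=\min\{\operatorname{Im}m,\ |z|+\delta_-\}.$$

Thus $B$ is the largest entry of the Green function of the random walk $S$, killed with probability $1-|m|^2$ per step, with the visit at time zero omitted. Expanding in powers of $S$ gives

$$\max\Big\{\frac1M,\ \frac1{N(1-|m|^2)}\Big\}\le B\le\frac1{M(1-|m|^2)}\le\frac{C\operatorname{Im}m}{M\eta}.\tag{1.5}$$

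If the walk spreads out, $B$ is much smaller than this upper bound.

**Theorem 1.** *Assume (1.1) and fix $\gamma>0$. For all $z$ with $B\le N^{-\gamma}\beta^2$,*

$$\max_{i,j}|G_{ij}-\delta_{ij}m|\prec\sqrt B,\qquad |m_N-m|\prec\frac{B}{\sqrt{\kappa+\eta}}.\tag{1.6}$$

*Moreover, in the $\ell^2$ operator norm,*

$$\Big\|\big(|G_{ij}|^2\big)_{i,j}-\frac{|m|^2}{1-|m|^2S}\Big\|\prec\frac{\sqrt B}{\eta}.\tag{1.7}$$

The deterministic matrix in (1.7) has norm $\operatorname{Im}m/\eta$, so the relative error is at most $N^{-\gamma/2+\varepsilon}$. The error $\sqrt B$ in (1.6) is the size of the resolvent entries predicted by the diffusion approximation of [11].

The first corollary contains the main theorem of [1] and removes $\widetilde\Gamma$ from it. A condition on $S$ remains only near $z=0$.

**Corollary 2.** *Assume (1.1) and fix $\gamma\in(0,1)$. The bounds (1.3), and (1.4) when $|E|\ge2$, hold whenever*

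$$M\eta\,\min\{1,\ |z|+\delta_-\}^2\ge M^\gamma.$$

In the next statement, fix $\gamma,c>0$ and put $\mathcal I=\{E:|E|\le2-c,\ |E|+\delta_-\ge c\}$. The bounds hold simultaneously for all unit eigenvectors $u$ of $H$ with eigenvalue in $\mathcal I$.

**Corollary 3.** *Assume (1.1).*

*(a) If $n=n_N\ge1$ satisfies $\max_{i,j}\sum_{k=1}^n(S^k)_{ij}\le N^{-\gamma}$, then $\|u\|_\infty^2\le C/n$ w.h.p.*

*(b) If the second largest eigenvalue of $S$ is at most $1-N^\gamma/M$, then $\|u\|_\infty^2\prec1/N$.*

*(c) Let the index set be a $d$-dimensional discrete torus of side greater than $2W$, where $W\in\mathbb N$. Suppose that $s_{ij}\le CW^{-d}$ for all $i,j$, and that $s_{ij}\ge cW^{-d}$ when $|i-j|_\infty\le W$. Then $\delta_-$ is bounded below and, with $\alpha=1-|m|^2$,*

$$B\le\frac C{N\alpha}+C\begin{cases}W^{-1}\alpha^{-1/2},&d=1,\\ W^{-2}\log N,&d=2,\\ W^{-d},&d\ge3.\end{cases}\tag{1.8}$$

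*Hence $\|u\|_\infty^2\prec W^{-2}+N^{-1}$ for $d=1$, and $\|u\|_\infty^2\prec N^{-1}$ for $d\ge2$.*

Part (c) needs no Gaussianity, block structure, translation invariance or decay of the profile. For example, it covers the profiles $(1+|i-j|/W)^{-d-a}$, $a>0$, in $d\ge2$, which are discussed but not treated in [5].

For their specific models, the band matrix papers above also prove results that are not claimed here: spatial decay of $G$, quantum unique ergodicity, universality, and in [10] polylogarithmic widths.

### 1.4 Method

We use the method of characteristics, which goes back to Pastur. It was applied to local laws in [12] and to band matrices in [13, 3]. We drive it by resampling entries, so the law of $H$ never changes and no comparison with Gaussian matrices is needed. A different jump process serves this purpose in work of Henheik and Knowles [14].

The main new step is to regard $(|G_{ij}|^2)$ as the edge weights of a graph and to follow the Laplacian of that graph. We compare it with its deterministic counterpart in a Dirichlet-form norm. In this norm the linearized flow is a contraction for every $S$. A Nash-type inequality, which involves only $B$, controls the noise.

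Passing to the Laplacian is related to the sum-zero regularizations of [3, 4]. For the two-dimensional block model, [10] also closes the flow at two resolvents and uses an operator-norm estimate.

## 2. Preliminaries

### 2.1 Truncation and notation

For $s_{ij}>0$ let $\zeta=h_{ij}/\sqrt{s_{ij}}$. By (1.1) there is $\ell=N^{o(1)}$, with $\ell\ge\log N$, such that $q=\mathbb E|\zeta|^21_{|\zeta|>\ell}$ is smaller than every power of $N$, uniformly in $i,j$. If $q>0$, put

$$a=\frac{1-q}q\,\mathbb E\zeta1_{|\zeta|>\ell},\qquad r=(2-q-|a|^2)^{1/2}.$$

Then $|a|\le1/\ell$. Using independent randomness, replace $\zeta$ by $\zeta1_{|\zeta|\le\ell}$ with probability $1-q$, and by each of $a\pm r$ with probability $q/2$. This preserves the mean and variance, keeps all moments bounded, and leaves $H$ unchanged w.h.p. We may therefore assume

$$|h_{ij}|\le\ell\sqrt{s_{ij}}.$$

From now on, $X\lesssim Y$ and $X=O(Y)$ mean $|X|\le C\ell^CY$, so they absorb logarithms. The letters $C,c$ denote true constants. We write $\mathbf e_x$ for the basis vectors, $\mathbf 1$ for the all-ones vector, and $D_f=\operatorname{diag}(f)$. For a matrix $U$, $\operatorname{Im}U=(U-U^*)/2i$. Unmarked norms are Euclidean or $\ell^2$ operator norms.

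Fix $z$ with $\eta\ge N^{-2}$. Put $\tau=|m|^2$, $\omega=m/|m|$ and $\mu=\operatorname{Im}\omega$. For $0<t\le\tau$ define

$$\alpha=\alpha_t=1-t,\qquad \Theta_t=(1-tS)^{-1},\qquad R=(\sqrt t\,H+\bar\omega+t\omega)^{-1}.$$

Thus $R$ is a resolvent of $\sqrt tH$ at a point with imaginary part $\mu\alpha$. At $t=\tau$ we have $G=|m|R$ and $\mu\alpha_\tau=|m|\eta$. Set

$$\Lambda=\max_{x,y}|R_{xy}-\omega\delta_{xy}|,\qquad P_{xy}=|R_{xy}|^2,\qquad T=SP,\qquad L=1-S.$$

The following inequalities of quadratic forms are checked on each eigenvalue of $S$. For $s\le t\le\tau$,

$$\Theta_t\ge\tfrac12,\qquad \Theta_s\le2\Theta_t,\qquad \alpha_t\Theta_t\le\alpha_s\Theta_s\le1,\qquad L\le2\Theta_\tau^{-1}.\tag{2.1}$$

### 2.2 Estimates at a fixed time

**Lemma 4.** *For $t\le\tau$, $\ \|(1-t\omega^2S)^{-1}\|_{\infty\to\infty}\le C(\log N)^2/\beta$.*

*Proof.* Let $b=\|(1-t\omega^2S)^{-1}\|^{-1}\le2$. Each eigenvalue of $t\omega^2S$ has the form $m^2x$ with $x\in[0,1]$ or $-1+\delta_-\le x<0$. In the first case $2|1-m^2x|\ge|1-m^2|\ge\operatorname{Im}m$. In the second, $2|1-m^2x|\ge|1+m^2|=|zm|$ and $|1-m^2x|\ge\delta_-$. Hence $b\ge c\beta$.

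For $\|v\|_\infty\le1$ put
$$\varphi(u)=\big[\big(1-(1-ub/4)t\omega^2S\big)^{-1}v\big]_i .$$
This function is analytic and bounded by $2\sqrt N/b$ for $|u|\le2$. For $0<u\le1$, the Neumann series gives $|\varphi(u)|\le4/(ub)$.

The Taylor polynomial $p$ of $\varphi$ of degree $n=\lceil\log_2N\rceil$ is within $2/b$ of $\varphi$ on $[0,1]$. Markov's inequality $\sup_{[0,1]}|p'|\le2n^2\sup_{[0,1]}|p|$ therefore gives
$$|\varphi(0)|\le\sup_{[0,1]}|p|\le2\sup_{[1/(4n^2),1]}|p|\le Cn^2/b.\qquad\square$$

The next lemma is the Schur complement and fluctuation averaging argument of [1]. We include the proof because [1] states it only for $\eta\ge1/M$.

**Lemma 5.** *Fix $t\le\tau$ and deterministic $M^{-1/2}\le\lambda_1\le\lambda\le N^{-c}$. If $\Lambda\prec\lambda$, then*
$$|N^{-1}\operatorname{tr}R-\omega|\prec\lambda^2/|1-t\omega^2|.$$
*If also $\max T_{xy}\prec\lambda_1^2$, then $\Lambda\prec\lambda_1+\lambda^2/\beta$.*

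*Proof.* The hypothesis on $T$ is automatic for $\lambda_1=\lambda$, so we may assume it. An upper index $(u)$ means that row and column $u$ are removed. For $i,j\ne u$,

$$R_{ij}=R^{(u)}_{ij}+\frac{R_{iu}R_{uj}}{R_{uu}},\qquad \frac1{R_{ii}}=\frac1{R_{ii}^{(u)}}-\frac{R_{iu}R_{ui}}{R_{ii}R_{ii}^{(u)}R_{uu}}.\tag{2.2}$$

The same identities hold for minors. So the bound $\Lambda\prec\lambda$ persists when boundedly many indices are removed.

Let $\mathbb E_i$ be the expectation over row $i$, and put $Q_i=1-\mathbb E_i$ and $\xi_i=Q_i(1/R_{ii})$. Schur's formulas read

$$\frac1{R_{ii}}=\sqrt t\,h_{ii}+\bar\omega+t\omega-t\sum_{k,l\ne i}h_{ik}R^{(i)}_{kl}h_{li},\qquad R_{ij}=-\sqrt t\,R_{ii}\sum_{k\ne i}h_{ik}R^{(i)}_{kj}\quad(i\ne j).$$

Linear forms and off-diagonal quadratic forms in independent standardized variables with bounded moments are $\prec$ the $\ell^2$ norm of their coefficients [1, Theorem C.1]. Together with (2.2), this gives

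$$|\xi_i|+\max_{j\ne i}|R_{ij}|\prec\lambda_1+\lambda^2.\tag{2.3}$$

With $v_i=R_{ii}-\omega$, the first Schur formula also gives, entrywise,

$$(1-t\omega^2S)v+\omega^2\xi\prec\lambda^2.\tag{2.4}$$

We claim that deterministic weights with $|a_k|\le1/M$ and $\sum|a_k|\le1$ satisfy

$$\sum_ka_k\xi_k\prec\lambda^2.\tag{2.5}$$

All variables involved are bounded by powers of $N$, so $\prec$ bounds pass through conditional expectations. For a set $J\ni k$ of bounded size, we have
$$\Big(\prod_{u\in J}Q_u\Big)\frac1{R_{kk}}\prec\lambda^{|J|}.$$
For $|J|=1$ this is (2.3). For each further $u\in J$ in turn, apply (2.2) to every factor. The term containing no correction is independent of row $u$ and is killed by $Q_u$. Every other term gains at least one off-diagonal factor, and two at the first step.

Now take a product of $p$ factors $\xi_k$ or $\bar\xi_k$ involving $r$ distinct indices. In each factor insert $\prod_u(\mathbb E_u+Q_u)$, with $u$ running over these indices. A term has nonzero expectation only if each $Q_u$ occurs in at least two factors. The expectation is therefore $\prec\lambda^{2r}$. Such index tuples have total weight at most $C(p)M^{r-p}\le C(p)\lambda^{2(p-r)}$. Thus $\mathbb E|\sum a_k\xi_k|^p\prec\lambda^{2p}$ for all even $p$, which proves (2.5).

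Averaging (2.4) and using (2.5) gives the first assertion. Applying $S$ to (2.4), and using (2.5) and Lemma 4, gives $\|Sv\|_\infty\prec\lambda^2/\beta$. The second assertion now follows from (2.3) and (2.4). $\square$

## 3. The resampling flow

In Sections 3–5 we assume $B\le N^{-\gamma}\beta^2$. By (1.2) and (1.5), $\alpha_\tau\ge1/N$ and $\eta\ge N^{-3/2}$. In particular $\int_0^\tau dt/\alpha_t\le\log N$.

Fix $0<\nu\le\gamma/20$ and put

$$\Psi=\sqrt B,\qquad\lambda=N^\nu\Psi,\qquad\theta=\lambda/\mu.$$

Then

$$M^{-1/2}\le\Psi\le\lambda\le\theta\le N^{-9\nu},\qquad \sqrt\theta\,\lambda^2\le B,\qquad\theta\lambda\le\Psi.\tag{3.1}$$

### 3.1 The process

Start from $H$ at time $t_0=N^{-20}$. Give each pair $I=\{a,b\}$, $a\le b$, an independent Poisson clock of rate $1/(2t)$. When it rings, replace $h_{ab}$ by a fresh sample $h'_{ab}$ from its law, and $h_{ba}$ by the conjugate. At each time, $H_t$ has the law of $H$. From now on $R,P,T,\Lambda$ are evaluated at $(t,H_t)$. Since $\|H\|\le N$,

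$$\|R_{t_0}-\omega\|\le CN^{-9}.\tag{3.2}$$

A prime denotes the value after a jump. For a quantity $\Xi$ depending on the present state and on the jump $(I,h'_{ab})$, write

$$\mathbf J_I[\Xi]=\frac1{2t}\mathbb E_{h'_{ab}}\Xi,\qquad \mathbf J=\sum_I\mathbf J_I.$$

By Dynkin's formula, an observable $\mathcal O(t,H_t)$ is the sum of three terms: its initial value, the time integral of its *drift* $\partial_t\mathcal O+\mathbf J[\mathcal O'-\mathcal O]$, and a martingale, which is the compensated sum of its jumps.

The following lemma is the Ahlswede–Winter trace-exponential argument in continuous time.

**Lemma 6.** *Let $\mathcal M$ be a compensated sum of jumps $\Xi$, which are square matrices of size at most $N$. Suppose that, up to a stopping time and for a deterministic $a$,*
$$\|\Xi\|\le a,\qquad \|\mathbf J[\Xi^*\Xi]\|+\|\mathbf J[\Xi\Xi^*]\|\le a^2/\alpha_t.$$
*Then w.h.p. $\|\mathcal M_t\|\lesssim a$ for all $t\le\tau$ up to and including that time.*

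*Proof.* Stop the process, scale to $a=1$, and pass to Hermitian dilations. By the Golden–Thompson inequality and $e^\Xi\le1+\Xi+\Xi^2$, the drift of $\operatorname{tr}e^{\mathcal M}$ satisfies
$$\mathbf J\big[\operatorname{tr}e^{\mathcal M+\Xi}-\operatorname{tr}e^{\mathcal M}(1+\Xi)\big]\le\alpha_t^{-1}\operatorname{tr}e^{\mathcal M}.$$
So $\alpha_t\operatorname{tr}e^{\mathcal M_t}$ is a positive supermartingale, and $\mathbb P(\sup\|\mathcal M_t\|\ge x)\le2N^2e^{-x}$. Take $x=(\log N)^2$. $\square$

### 3.2 Admissible states

Let $\tilde s_{ab}=\frac12(s_{ab}+|h_{ab}|^2)\lesssim s_{ab}$ and $\tilde L=D_{\tilde S\mathbf 1}-\tilde S$. Call $H$ *good* if

$$\|\tilde S\mathbf 1-\mathbf 1\|_\infty+\big\|\Theta_\tau^{1/2}(\tilde L-L)\Theta_\tau^{1/2}\big\|\le\ell^4M^{-1/2}.\tag{3.3}$$

This holds w.h.p., by the matrix Bernstein inequality [15]. That inequality states that independent centred Hermitian $N\times N$ matrices with $\|X_k\|\le a$ and $\|\sum\mathbb EX_k^2\|\le v$ satisfy
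$$\mathbb P\Big(\Big\|\sum X_k\Big\|\ge x\Big)\le2N\exp\Big(-\frac{x^2}{2v+2ax/3}\Big).$$
The scalar case handles the row sums. For the second term we argue as in spectral sparsification [16]. The matrix in question is
$$\sum_{a<b}(\tilde s_{ab}-s_{ab})\chi_{ab}\chi_{ab}^*,\qquad \chi_{ab}=\Theta_\tau^{1/2}(\mathbf e_a-\mathbf e_b).$$
Here $\|\chi_{ab}\|^2\le2(1+B)\le4$, and $\sum_{a<b}s_{ab}\chi_{ab}\chi_{ab}^*=\Theta_\tau L\le2$. So the summands have norm at most $C\ell^2/M$, and $v\le C\ell^4/M$.

The jump chain is stationary and independent of the jump times, and the expected number of jumps is at most $N^3$. Hence w.h.p. $H_t$ is good for all $t\in[t_0,\tau]$.

Call $(t,H)$ *admissible* if $H$ is good and $\Lambda\le\lambda$. Let $\sigma$ be the first time at which $H_t$ is not good or $\Lambda_t\ge\lambda$, with $\sigma=\infty$ if there is none.

For the rest of this section the state is admissible. The Ward identity $RR^*=R^*R=\operatorname{Im}R/(\mu\alpha)$ gives

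$$\|R\|\le\frac1{\mu\alpha},\qquad\Big|(RR^*)_{xy}-\frac{\delta_{xy}}\alpha\Big|\le\frac\theta\alpha.\tag{3.4}$$

In particular $\rho:=P\mathbf 1=P^{\mathsf T}\mathbf 1$ satisfies $|\alpha\rho_x-1|\le\theta$. Put $S_x=\operatorname{diag}\big((s_{xy})_y\big)$ and $\bar S=S+M^{-1}\mathrm{Id}$. Then

$$P_{xy}\le\lambda^2+C\delta_{xy},\qquad(\bar SP)_{xy}+(P\bar S)_{xy}\le C\lambda^2,\qquad\|S_x^{1/2}R\|^2=\|S_x^{1/2}R^*\|^2\le\frac{2\theta}\alpha.\tag{3.5}$$

For the last bound, (3.4) shows that $S_x^{1/2}RR^*S_x^{1/2}-S_x/\alpha$ has Hilbert–Schmidt norm at most $\theta/\alpha$.

### 3.3 Jumps and drift of the resolvent

A jump at $I=\{a,b\}$ adds to $\sqrt tH$ a Hermitian matrix $\Delta$ supported on $I\times I$. Write $|\Delta|=|\Delta_{ab}|$, and let $1_I$ be the coordinate projection onto $I$. Then

$$\Delta^2=|\Delta|^21_I,\qquad|\Delta|\le2\ell M^{-1/2},\qquad\mathbf J_I|\Delta|^2=\tilde s_{ab},\qquad\mathbf J[\Delta]=-\frac H{2\sqrt t}.$$

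The resolvent identity gives $R'=R-RYR$, where $Y=\Delta(1+1_IR\Delta)^{-1}$ is supported on $I\times I$. Expanding the inverse,

$$\big\|Y-\Delta+\omega|\Delta|^21_I\big\|\le C(\Lambda+|\Delta|)|\Delta|^2\le C\lambda|\Delta|^2.\tag{3.6}$$

If $a\neq b$, the diagonal entries of $Y$ are at most $C|\Delta|^2$. Hence, for vectors $p,q$ not depending on the jump,

$$\mathbf J|p^*Yq|^2\lesssim\sum_{x,y}\bar S_{xy}|p_x|^2|q_y|^2.\tag{3.7}$$

Since $\partial_tR=-R\big(H/(2\sqrt t)+\omega\big)R$, the drift of $R$ is $RVR$, where

$$V=-\omega-\mathbf J[Y-\Delta],\qquad\|V\|\le C\Lambda+C\ell^4M^{-1/2}\le C\lambda.\tag{3.8}$$

The norm bound follows from (3.3) and (3.6) by estimating row and column sums. Consequently the drift of $P_{xy}$ is

$$2\operatorname{Re}\overline{R_{xy}}\,(RVR)_{xy}+\mathbf J|(RYR)_{xy}|^2.\tag{3.9}$$

## 4. The Laplacian of the squared resolvent

Define

$$\mathcal L=D_\rho-P,\qquad\mathcal K=\alpha^{-1}-\Theta_t=\alpha^{-1}tL\Theta_t,\qquad A=\alpha^{-1}\Theta_t\Theta_\tau^{-1}.$$

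The real matrix $\mathcal L$ has zero row and column sums, but need not be symmetric. We measure its distance from $\mathcal K$ by

$$r_t=\|A^{-1/2}(\mathcal L-\mathcal K)A^{-1/2}\|.$$

**Proposition 7.** *W.h.p., for all $t\in[t_0,\tau]$ with $t<\sigma$,*
$$r_t\lesssim\theta,\qquad\|P-\Theta_t\|\lesssim\theta/\alpha_t.$$

### 4.1 The norm defined by $A$

By (2.1),

$$\frac1{2N}\le A\le\frac2\alpha,\qquad L\le2\Theta_\tau^{-1}\le4\alpha A,\qquad0\le\mathcal K\le2A.\tag{4.1}$$

Since $A^{-1}=\alpha+\alpha(\tau-t)S\Theta_\tau$, we have the Nash-type inequality

$$\|A^{-1/2}u\|^2\le\alpha\|u\|_2^2+\alpha^2B\|u\|_1^2.\tag{4.2}$$

In Sections 4.1–4.3, the state is admissible, $r_t\le1$, and $f,g$ are real vectors with $\langle f,Af\rangle=\langle g,Ag\rangle=1$. Every bound stated for $f$ also holds for $g$.

Let $X_f=D_fR-RD_f$. Then $\|X_f\|_{\rm HS}^2=\sum P_{xy}(f_x-f_y)^2=2\langle f,\mathcal Lf\rangle$. By (4.1) and Cauchy–Schwarz,

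$$\|X_f\|_{\rm HS}^2\le6,\qquad\sum_{a,b}s_{ab}(f_a-f_b)^2\le8\alpha,\qquad\|\mathcal Lf\|^2+\|\mathcal L^{\mathsf T}f\|^2\le\frac C\alpha.\tag{4.3}$$

Given $I=\{a,b\}$, put $f_I=(f_a+f_b)/2$ and $\hat f=f-f_I\mathbf 1$, and define
$$\phi_I(f)^2=\sum_{k\in I}\sum_x(P_{xk}+P_{kx})\hat f_x^2.$$
For $k\in I$ we have $\hat f_x^2\le2(f_x-f_k)^2+(f_a-f_b)^2$. So (4.3) gives

$$\mathbf J\big[|\Delta|^2\phi_I(f)^2\big]\lesssim1.\tag{4.4}$$

We also need, for every index $k$,

$$\|D_fR\mathbf e_k\|^2+\|D_fR^*\mathbf e_k\|^2\le C\alpha.\tag{4.5}$$

To prove this, write $f=\alpha Af+(\tau-t)S\Theta_tf$. The first summand has squared $\ell^2$ norm at most $2\alpha$. The second has $\ell^\infty$ norm at most $\alpha\sqrt B$, because
$$\|A^{-1/2}\Theta_tS\mathbf e_x\|^2=\langle S\mathbf e_x,\alpha\Theta_t\Theta_\tau S\mathbf e_x\rangle\le(S\Theta_\tau S)_{xx}\le B.$$
Now use $P_{xk},P_{kx}\le C$ for the first summand and $\rho_k\le2/\alpha$ for the second.

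### 4.2 The drift

**Lemma 8.** *The drift of $\mathcal L$ equals*
$$\alpha^{-2}-(\alpha^{-1}-\mathcal L)S(\alpha^{-1}-\mathcal L)+\mathcal E,\qquad\text{with}\quad\|A^{-1/2}\mathcal EA^{-1/2}\|\lesssim\theta/\alpha.$$

*Proof.* For a matrix $U$ put $q_f(U)=\sum_{x,y}f_x(g_x-g_y)|U_{xy}|^2$, so that $\langle f,\mathcal Lg\rangle=q_f(R)$. Holding $f$ and $g$ fixed, (3.9) shows that the drift of this quantity is

$$2\operatorname{Re}\operatorname{tr}(X_g^*D_fRVR)+\mathbf J\,q_f(RYR).\tag{4.6}$$

We must compute it up to $O(\theta/\alpha)$. Introduce the Hermitian matrix
$$Z=RD_gR^*-R^*D_gR=-X_gR^*-X_g^*R.$$
The Ward identity gives $RX_g^*R=Z/(2i\mu\alpha)$. Hence, for every $U$,

$$2\operatorname{Re}\operatorname{tr}(X_g^*RUR)=\frac1{\mu\alpha}\operatorname{tr}(Z\operatorname{Im}U).\tag{4.7}$$

The form $q_{\mathbf 1}$ vanishes on normal matrices, in particular on $R$ and on $R-RYR$. As $\Delta$ is Hermitian, it follows that
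$$q_{\mathbf 1}(RYR)=2\operatorname{Re}\operatorname{tr}(X_g^*RYR)=\frac1{\mu\alpha}\operatorname{tr}\big(Z\operatorname{Im}(Y-\Delta)\big).$$

In (4.6), substitute $D_fR=X_f+RD_f$ and $q_f=q_{\hat f}+f_Iq_{\mathbf 1}$. The drift becomes

$$2\operatorname{Re}\operatorname{tr}(X_g^*X_fVR)+\frac1{\mu\alpha}\operatorname{tr}(Z\operatorname{Im}U)+\mathbf J\,q_{\hat f}(RYR),\tag{4.8}$$

where now
$$U=D_fV+\mathbf J[f_I(Y-\Delta)]=-\omega D_f-\mathbf J[D_{\hat f}(Y-\Delta)].$$

*First term.* By (4.3) it is at most $12\|V\|\|R\|\le C\theta/\alpha$.

*Second term.* Replacing $Y-\Delta$ by $-\omega|\Delta|^21_I$ turns $U$ into $-\omega D_{f-\tilde Lf/2}$. By (3.6), the resulting error in (4.8) is
$$\lesssim\frac\theta\alpha\sum_{a,b}s_{ab}|f_a-f_b|\big(|Z_{aa}|+|Z_{ab}|\big)\lesssim\frac\theta\alpha.$$
Here we used (4.3) and the bound $|Z_{ab}|\le C\alpha^{-1/2}(\|X_g\mathbf e_a\|+\|X_g^*\mathbf e_a\|)$, valid for all $a,b$. Since $Z_{aa}=-((\mathcal L-\mathcal L^{\mathsf T})g)_a$, the second term equals

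$$\alpha^{-1}\big\langle f,(1-\tfrac12\tilde L)(\mathcal L-\mathcal L^{\mathsf T})g\big\rangle+O(\theta/\alpha).\tag{4.9}$$

*Third term.* Put $F^f=R^*D_{\hat f}R$ and $F^g=RD_{\hat g}R^*$. These matrices depend on $I$. We have

$$q_{\hat f}(RYR)=\operatorname{tr}\big(R^*D_{\hat f}D_{\hat g}R\;YRR^*Y^*\big)-\operatorname{tr}\big(F^fYF^gY^*\big).$$

On $I\times I$, the entries of $R^*D_{\hat f}D_{\hat g}R$, $F^f$ and $F^g$ are bounded respectively by
$$\phi_I(f)\phi_I(g),\qquad C\alpha^{-1/2}\phi_I(f),\qquad C\alpha^{-1/2}\phi_I(g).$$
By (3.4) and (3.6), $YRR^*Y^*=\alpha^{-1}|\Delta|^2(1_I+O(\theta))$. Use this in the first trace, and replace $Y$ by $\Delta$ in the second. The error is $O\big(\theta\alpha^{-1}|\Delta|^2\phi_I(f)\phi_I(g)\big)$, which contributes $O(\theta/\alpha)$ by (4.4).

For $a\ne b$,
$$\operatorname{tr}(F^f\Delta F^g\Delta)=|\Delta|^2\Big(F^f_{aa}F^g_{bb}+F^f_{bb}F^g_{aa}+O\big(|F^f_{ab}||F^g_{ab}|\big)\Big).$$
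Since $F^f=R^*X_f+R^*RD_{\hat f}$, the bounds (3.4), (3.5) and (4.3) give
$$\sum_{a\ne b}s_{ab}|F^f_{ab}|^2\le2\sum_b\|S_b^{1/2}R^*X_f\mathbf e_b\|^2+\frac{\theta^2}{\alpha^2}\sum_{a,b}s_{ab}(f_a-f_b)^2\le\frac{C\theta}\alpha.$$
The same holds for $F^g=-RX_g^*+RR^*D_{\hat g}$. So the off-diagonal entries contribute $O(\theta/\alpha)$. Up to this error, the third term is the following sum over ordered pairs, including $a=b$:

$$\sum_{a,b}\tilde s_{ab}\Big[\alpha^{-1}\sum_xP_{xa}\hat f_x\hat g_x-F^f_{aa}F^g_{bb}\Big].\tag{4.10}$$

Since $\hat f_a=(f_a-f_b)/2$ and $\hat g_b=-\hat g_a$, we have the exact identities

$$\sum_xP_{xa}\hat f_x\hat g_x=\sum_xP_{xa}(f_x-f_a)(g_x-g_a)-\hat g_a(\mathcal L^{\mathsf T}f)_a-\hat f_a(\mathcal L^{\mathsf T}g)_a+\rho_a\hat f_a\hat g_a,$$

$$-F^f_{aa}F^g_{bb}=\big(\rho_a\hat f_a-(\mathcal L^{\mathsf T}f)_a\big)\big(\rho_b\hat g_a+(\mathcal Lg)_b\big).$$

Inserting them into (4.10) produces eight sums. By (4.3), each is $O(1/\alpha)$ even with absolute values inside. At a cost $O(\theta/\alpha)$ we may therefore replace $\rho_a,\rho_b$ by $1/\alpha$, and replace $\sum_b\tilde s_{ab}$ by $1$ in the first sum. Now use

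$$\sum_b\tilde s_{ab}\hat f_a=\tfrac12(\tilde Lf)_a,\qquad\sum_a\tilde s_{ab}\hat f_a=-\tfrac12(\tilde Lf)_b,\qquad\sum_{a,b}\tilde s_{ab}\hat f_a\hat g_a=\tfrac12\langle f,\tilde Lg\rangle,$$

and $\sum_{x,a}P_{xa}(f_x-f_a)(g_x-g_a)=\langle f,(\mathcal L+\mathcal L^{\mathsf T})g\rangle$. The third term becomes

$$\Big\langle f,\Big[\alpha^{-1}(1-\tfrac12\tilde L)(\mathcal L+\mathcal L^{\mathsf T})-\alpha^{-1}\mathcal L\tilde L+\alpha^{-2}\tilde L-\mathcal L\tilde S\mathcal L\Big]g\Big\rangle+O(\theta/\alpha).\tag{4.11}$$

*Conclusion.* When (4.9) and (4.11) are added, $\mathcal L^{\mathsf T}$ cancels. What remains is the bilinear form of
$$\alpha^{-1}\big((1-\tilde L)\mathcal L+\mathcal L(1-\tilde L)\big)+\alpha^{-2}\tilde L-\mathcal L\tilde S\mathcal L.$$
By (4.1) and (4.3),
$$\|\Theta_\tau^{-1/2}f\|^2\le2\alpha,\qquad\|\Theta_\tau^{-1/2}\mathcal Lf\|^2+\|\Theta_\tau^{-1/2}\mathcal L^{\mathsf T}f\|^2\le C/\alpha.$$
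Also (3.3) implies $\|\tilde S-S\|\lesssim M^{-1/2}$. So, by (3.3), replacing $\tilde L,\tilde S$ by $L,S$ costs $O(M^{-1/2}/\alpha)$. This gives the asserted matrix. $\square$

### 4.3 The jumps

**Lemma 9.** *The matrix $\Xi=A^{-1/2}(\mathcal L'-\mathcal L)A^{-1/2}$ satisfies*
$$\|\Xi\|\lesssim\theta,\qquad\|\mathbf J[\Xi^{\mathsf T}\Xi]\|+\|\mathbf J[\Xi\Xi^{\mathsf T}]\|\lesssim\theta^2/\alpha.$$

*Proof.* Using $\rho_x=\operatorname{Im}R_{xx}/(\mu\alpha)$, we find that $\langle f,(\mathcal L'-\mathcal L)g\rangle$ equals

$$-\frac{\operatorname{Im}\operatorname{tr}(YRD_fD_gR)}{\mu\alpha}+2\operatorname{Re}\operatorname{tr}(YRD_gR^*D_fR)-\operatorname{tr}(R^*D_fR\,Y\,RD_gR^*\,Y^*).$$

By (4.5) and (3.4), the three terms are at most $C|\Delta|/\mu$, $C|\Delta|/\mu$ and $C|\Delta|^2$. This proves the first bound.

For the second, let $u=(\mathcal L'-\mathcal L)g$. We show that $\mathbf J\|A^{-1/2}u\|^2\lesssim\theta^2/\alpha$. Write $u=u^{(1)}+u^{(2)}$, where

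$$u^{(1)}_x=-2\operatorname{Re}(RYRX_g^*)_{xx},\qquad u^{(2)}_x=\sum_y|(RYR)_{xy}|^2(g_x-g_y).$$

We have $\|RX_g^*\|_{\rm HS}^2\le6(\mu\alpha)^{-2}$. By (3.7) and (3.5),
$$\mathbf J\|u^{(1)}\|_2^2\lesssim\sum_{x,y}(P\bar S)_{xy}|(RX_g^*)_{yx}|^2\lesssim\theta^2\alpha^{-2}.$$
By Cauchy–Schwarz, $\|u^{(1)}\|_1\le C|\Delta|\alpha^{-1/2}\sum_{k\in I}\|\mathbf e_k^*RX_g^*\|$. Hence $\mathbf J\|u^{(1)}\|_1^2\lesssim\mu^{-2}\alpha^{-3}$. Now (4.2) gives
$$\mathbf J\|A^{-1/2}u^{(1)}\|^2\lesssim(\theta^2+B\mu^{-2})/\alpha\le2\theta^2/\alpha.$$

Next, $|g_x-g_y|\le|\hat g_x|+|\hat g_y|$ gives
$$|u^{(2)}_x|\le C|\Delta|^2\sum_{k\in I}P_{xk}\big(\alpha^{-1}|\hat g_x|+\alpha^{-1/2}\phi_I(g)\big).$$
Therefore
$$\|u^{(2)}\|_2\le C|\Delta|^2\alpha^{-1}\phi_I(g),\qquad\|u^{(2)}\|_1\le C|\Delta|^2\alpha^{-3/2}\phi_I(g).$$
By (4.2) and (4.4), $\mathbf J\|A^{-1/2}u^{(2)}\|^2\lesssim1/(M\alpha)\le\theta^2/\alpha$.

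This bounds $\mathbf J[\Xi^{\mathsf T}\Xi]$. Replacing $H$ by $H^{\mathsf T}$ preserves the hypotheses and transposes $\mathcal L$, which gives the bound on $\mathbf J[\Xi\Xi^{\mathsf T}]$. $\square$

### 4.4 Proof of Proposition 7

Let $\sigma'$ be the minimum of $\sigma$, $\tau$ and the first time at which $r_t\ge\sqrt\theta$. Put $\mathcal D=\mathcal L-\mathcal K$. Then $\alpha^{-1}-\mathcal L=\Theta_t-\mathcal D$ and $\partial_t\mathcal K=\alpha^{-2}-\Theta_tS\Theta_t$. By Lemma 8, the drift of $\mathcal D$ before $\sigma'$ is

$$\Theta_tS\mathcal D+\mathcal DS\Theta_t+(\mathcal E-\mathcal DS\mathcal D).$$

Since $r_t^2\|A\|\le2\theta/\alpha$, the matrix $\widehat{\mathcal E}=A^{-1/2}(\mathcal E-\mathcal DS\mathcal D)A^{-1/2}$ has norm $O(\theta/\alpha)$.

Because $\partial_t\Theta_t^{-1}=-S$, the two linear terms cancel in the drift of $\Theta_t^{-1}\mathcal D\Theta_t^{-1}$. Set
$$\widehat{\mathcal D}=A^{-1/2}\mathcal DA^{-1/2},\qquad \Phi_t=A^{-1/2}\Theta_t=(\alpha_t\Theta_t\Theta_\tau)^{1/2},\qquad U_{t,s}=\Phi_t\Phi_s^{-1}.$$
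Integrating, for $t\le\sigma'$ we obtain

$$\widehat{\mathcal D}_t=U_{t,t_0}\widehat{\mathcal D}_{t_0}U_{t,t_0}+\int_{t_0}^tU_{t,s}\big(\widehat{\mathcal E}_s\,ds+d\mathcal M_s\big)U_{t,s},$$

where $\mathcal M$ is the compensated sum of the jumps $\Xi$ of Lemma 9.

By (2.1), $\|U_{t,s}\|\le1$ for $s\le t$. This is the contraction property mentioned in the introduction. The initial term is at most $N^{-1}$ by (3.2) and (4.1). The $ds$ integral is $O(\theta)$.

For the martingale, cut $[t_0,\tau]$ into at most $C\log N$ intervals $[s_j,s_{j+1}]$ on which $\alpha$ changes by at most a factor $2$. On such an interval $\|U_{s_j,s}\|\le2$, by (2.1). Lemmas 6 and 9 show that w.h.p. the stopped martingale $\int_{s_j}^{\,\cdot}U_{s_j,s}\,d\mathcal M_s\,U_{s_j,s}$ is $O(\theta)$ throughout the interval. Its contribution to $\widehat{\mathcal D}_t$ is obtained by multiplying on both sides by the contraction $U_{t,s_j}$.

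Summing over $j$, w.h.p. $r_t\lesssim\theta$ for all $t\le\sigma'$. This is smaller than $\sqrt\theta$, so right-continuity forces $\sigma'=\sigma\wedge\tau$. Finally, $P-\Theta_t=(D_\rho-\alpha^{-1})-\mathcal D$, so the second bound follows from (3.4) and (4.1). $\square$

## 5. Proof of Theorem 1

Put $\lambda_1=\sqrt{\lambda\Psi}=N^{\nu/2}\Psi$. We first turn the operator bound of Proposition 7 into an entrywise gain.

**Lemma 10.** *W.h.p., for all $t\in[t_0,\tau]$ with $t<\sigma$ and all $x,y$,*
$$(PT)_{xy}\lesssim\lambda_1^2/\alpha,\qquad T_{xy}\lesssim\lambda_1^2.$$

*Proof.* **Step 1: an integral inequality.** We have $T_{xy}=\|S_x^{1/2}R\mathbf e_y\|^2$. Put
$$p=R^*S_xR\mathbf e_y,\qquad w=\|S_x^{1/2}RYR\mathbf e_y\|.$$
The jump of $T_{xy}$ is $-2\operatorname{Re}p^*YR\mathbf e_y+w^2$. Its drift is $2\operatorname{Re}p^*VR\mathbf e_y+\mathbf J[w^2]$.

By (3.5) and (3.7),
$$\|p\|^2\le C\theta\lambda^2/\alpha,\qquad w\le C|\Delta|\lambda,\qquad\mathbf J[w^2]\lesssim(SP\bar SP)_{xy}\lesssim(SPT)_{xy}+B/\alpha\lesssim\lambda^2/\alpha.$$
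Together with (3.1), these bounds have three consequences.

- Each jump is at most $2T_{xy}^{1/2}w+w^2\le C|\Delta|\lambda^2\le CB$.
- $\mathbf J|T'_{xy}-T_{xy}|^2\lesssim\lambda^2\|p\|^2+\mathbf J[w^4]\lesssim\theta\lambda^4/\alpha\le B^2/\alpha$.
- $|p^*VR\mathbf e_y|\le C\sqrt\theta\lambda^2/\alpha\le CB/\alpha$.

Initially $T_{xy}\le C/M\le CB$. By Lemma 6, w.h.p.

$$T_{xy}(t)\lesssim B+\int_{t_0}^t(SPT)_{xy}(s)\,ds.\tag{5.1}$$

**Step 2: an $\ell^2$ bound.** Let $v=T\mathbf e_y$, a nonnegative vector. We have
$$\|v\|_1\le2/\alpha,\qquad\|v\|_\infty\le C\min\{\lambda^2,(M\alpha)^{-1}\},\qquad\|v\|_2\le C\lambda\alpha^{-1/2}.$$
The entries of $S\Theta_t$ increase with $t$, so they lie in $[0,B]$. Hence $\Theta_tv=S\Theta_tP\mathbf e_y$ has $\ell^\infty$ norm at most $2B/\alpha$ and $\ell^1$ norm at most $2/\alpha^2$. Proposition 7 now yields
$$\|Pv\|_2\le\|\Theta_tv\|_2+\|P-\Theta_t\|\,\|v\|_2\lesssim(\Psi+\theta\lambda)\alpha^{-3/2}\le2\Psi\alpha^{-3/2}.$$
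Multiply (5.1) by $v_x(t)$ and sum over $x$. This gives
$$\|v(t)\|_2^2\lesssim B/\alpha_t+\|v(t)\|_2\,\Psi\alpha_t^{-1/2}.$$
Therefore $\|v\|_2\lesssim\Psi\alpha^{-1/2}$.

**Step 3: an $\ell^\infty$ bound.** Since $\sum_{k\ne x}P_{xk}^2\le2\lambda^2/\alpha$,
$$(PT)_{xy}=P_{xx}v_x+\sum_{k\ne x}P_{xk}v_k\lesssim\frac1{M\alpha}+\frac{\lambda\Psi}\alpha\lesssim\frac{\lambda_1^2}\alpha.$$
Inserting this into (5.1) gives $T_{xy}\lesssim\lambda_1^2$. $\square$

It remains to show that the stopping time $\sigma$ is not reached. The jumps of $R_{xy}$ are at most $C|\Delta|\lesssim\lambda_1$. By (3.7) and Lemma 10, w.h.p. before $\sigma$,
$$\mathbf J|(RYR)_{xy}|^2\lesssim(PT)_{xy}+M^{-1}(P^2)_{xy}\lesssim\lambda_1^2/\alpha.$$
Apply Lemma 6, stopping also if this bound fails. It follows that w.h.p. the martingale part of every $R_{xy}$ is $O(\lambda_1)$ up to and including time $\sigma\wedge\tau$.

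The drift satisfies $|(RVR)_{xy}|\le2\|V\|/\alpha$. By (3.8) there is a true constant $C_*$ such that, w.h.p. for all $t_0\le s\le t\le\sigma\wedge\tau$,
$$\Lambda_t\le\Lambda_s+O(\lambda_1)+C_*\int_s^t\frac{\Lambda_u}{\alpha_u}\,du.$$
Gronwall's inequality gives

$$\Lambda_t\lesssim(\Lambda_s+\lambda_1)(\alpha_s/\alpha_t)^{C_*}.\tag{5.2}$$

Choose deterministic times $t_0<t_1<\dots<t_k=\tau$ with $(\alpha_{t_j}/\alpha_{t_{j+1}})^{C_*}\le N^{\nu/4}$. Since $\alpha_\tau\ge1/N$, we can take $k$ bounded independently of $N$. We prove by induction that

$$\sigma>t_j\ \text{ w.h.p.},\qquad\Lambda_{t_j}\prec\lambda_1.\tag{5.3}$$

For $j=0$ this follows from (3.2) and (3.3). Assume it for $j$. By (5.2), w.h.p. $\Lambda_t\le N^{\nu/3}\lambda_1<\lambda$ on $[t_j,\sigma\wedge t_{j+1}]$. The path is right-continuous and w.h.p. always good, so $\sigma>t_{j+1}$ w.h.p.

At the deterministic time $t_{j+1}$ we thus have $\Lambda\prec\lambda$, and Lemma 10 gives $\max T_{xy}\prec\lambda_1^2$. Since $H_{t_{j+1}}$ has the law of $H$, Lemma 5 applies and gives
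$$\Lambda_{t_{j+1}}\prec\lambda_1+\lambda^2/\beta\le\lambda_1+N^{2\nu-\gamma/2}\Psi\le2\lambda_1.$$
This proves (5.3).

At time $\tau$ we obtain $\Lambda\prec N^{\nu/2}\Psi$. Proposition 7 gives
$$\|P-\Theta_\tau\|\prec\frac{\lambda}{\mu\alpha_\tau}=\frac{N^\nu\Psi}{|m|\eta}.$$
Recall that $G=|m|R$ and that $\nu$ is arbitrarily small. This proves (1.7) and the first bound in (1.6). The second bound in (1.6) follows from the first assertion of Lemma 5, with $t=\tau$ and $\lambda=\Psi$. $\blacksquare$

## 6. Proofs of the corollaries

### Proof of Corollary 2

Fix $0<\nu<\gamma$. If $M\eta\operatorname{Im}m\ge M^\nu$, then (1.5) and the hypothesis give $B\le CM^{-\nu}\beta^2$. In this case (1.3) follows from Theorem 1, (1.5) and (1.2).

Otherwise, choose $\eta_1\in(\eta,10)$ such that $z_1=E+i\eta_1$ satisfies $M\eta_1\operatorname{Im}m(z_1)=M^\nu$. The first case applies at $z_1$. It gives
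$$\max_{i,j}|G_{ij}(z_1)-\delta_{ij}m(z_1)|\prec\frac{M^{\nu/2}}{M\eta_1},\qquad\eta_1\max_k\operatorname{Im}G_{kk}(z_1)\prec M^{\nu-1}.$$
The function $y\mapsto y\operatorname{Im}G_{kk}(E+iy)$ is increasing. By the Ward identity, for $y\le\eta_1$,
$$|\partial_yG_{ij}(E+iy)|\le y^{-1}\max_k\operatorname{Im}G_{kk}(E+iy)\le y^{-2}\eta_1\max_k\operatorname{Im}G_{kk}(z_1).$$
In the same way, $|\partial_ym|\le y^{-2}M^{\nu-1}$. Integrating from $\eta$ to $\eta_1$ gives $|G_{ij}(z)-\delta_{ij}m(z)|\prec M^\nu/(M\eta)$. As $\nu$ is arbitrary, both bounds in (1.3) follow.

The first assertion of Lemma 5, with $t=\tau$ and $\lambda=C\Pi$, now gives $|m_N-m|\prec\Pi^2/\sqrt{\kappa+\eta}$. For $|E|\ge2$ this is (1.4). $\square$

To compare domains, test $\widetilde\Gamma$ on the bottom eigenvector of $S$. This gives
$$\widetilde\Gamma\ge|1+m^2(1-\delta_-)|^{-1}\ge(|z|+\delta_-)^{-1}\ge c.$$
So the domain of [1, Theorem 2.3] with parameter $\gamma$ lies inside that of Corollary 2 with parameter $\gamma/2$.

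### Proof of Corollary 3

For $E\in\mathcal I$ and $\eta\le1$, the parameter $\beta$ is bounded below and $1-|m|^2\asymp\eta$. Suppose that $B(E+i\eta)\le N^{-\varepsilon}$ for all $E\in\mathcal I$, for some fixed $\varepsilon>0$. Then $\eta\ge 1/N$ by (1.5), and we apply Theorem 1 on an $\eta$-net of $\mathcal I$. An eigenvector whose eigenvalue is within $\eta$ of $E$ satisfies $|u_i|^2\le2\eta\operatorname{Im}G_{ii}(E+i\eta)$. Hence

$$\|u\|_\infty^2\le C\eta\quad\text{w.h.p.}\tag{6.1}$$

It remains to estimate $B$ in each case.

**(a)** Take $\eta=1/n$. Split $\sum_{k\ge1}\tau^{k-1}S^k$ into blocks of $n$ terms. Multiplication by a stochastic matrix does not increase the largest entry. Thus $B\le N^{-\gamma}\sum_{j\ge0}\tau^{jn}\le CN^{-\gamma}$.

For (b) and (c), let $v_i=S\mathbf e_i$, so that $\|v_i\|_1=1$ and $\|v_i\|_2^2\le1/M$. We have $S\Theta_\tau=S+\tau S\Theta_\tau S$, and $S\Theta_\tau S$ is positive semidefinite. With $\alpha=1-\tau$, it follows that

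$$B\le M^{-1}+\max_i\big\langle v_i,(\alpha+\tau L)^{-1}v_i\big\rangle.\tag{6.2}$$

**(b)** Split $v_i$ into its constant part and the orthogonal part. Then (6.2) gives $B\le M^{-1}+(N\alpha)^{-1}+CN^{-\gamma}$. Take $\eta=N^{-1+\varepsilon}$ in (6.1).

**(c)** Let $S_0$ be the Fejér kernel,
$$(S_0)_{ij}=\prod_{k=1}^dW^{-1}\big(1-|i_k-j_k|/W\big)_+.$$
It is stochastic. Its Fourier multiplier $\prod_k\big(\frac{\sin(Wp_k/2)}{W\sin(p_k/2)}\big)^2$ lies between $0$ and $1-c\min\{W^2|p|^2,1\}$.

By hypothesis, $S=c_1S_0+(1-c_1)S_1$ for a constant $c_1>0$ and a symmetric stochastic matrix $S_1$. Hence $\delta_-\ge c_1$, and $L\ge c_1(1-S_0)$ as quadratic forms. By operator monotonicity of the inverse and Plancherel's identity, (6.2) gives

$$B\le\frac C{W^d}+\frac CN\sum_{|p|\le1/W}\frac1{\alpha+W^2|p|^2},$$

where $p$ runs over the dual torus. The term $p=0$ gives $C/(N\alpha)$. The remaining terms give $CW^{-1}\alpha^{-1/2}$ for $d=1$, $CW^{-2}\log N$ for $d=2$, and $CW^{-d}$ for $d\ge3$. This is (1.8).

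Finally, apply (6.1) with $\eta=N^\varepsilon(W^{-2}+N^{-1})$ for $d=1$, and with $\eta=N^{-1+\varepsilon}$ for $d\ge2$. $\square$
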